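# Microlocal Arthur packets of unipotent representations of p-adic groups are unitary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the microlocal packet of an Arthur parameter consists of unitary modules, for every graded Hecke algebra of geometric type. We deduce Arthur's unitarity conjecture for the microlocal packets of unipotent representations of all p-adic reductive groups that split over an unramified extension, including all such exceptional groups. The proof is uniform. It uses no trace formula and no classification of unitary representations.

## 1. Introduction

### 1.1. The problem

Let $F$ be a finite extension of $\mathbb Q_p$ and $\mathbf G$ a connected reductive $F$-group. Let
$$\psi:W_F\times SL_2\times SL_2\to{}^L\mathbf G$$
be an Arthur parameter, so that $\psi|_{W_F}$ is bounded. Its two $SL_2$ factors give commuting triples $(e_i,h_i,f_i)$, $i=1,2$. Put
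$$\lambda(w)=\psi(w,a_w,a_w),\qquad a_w=\operatorname{diag}(|w|^{1/2},|w|^{-1/2}),$$
$$V_\lambda=\{y\in\operatorname{Lie}\mathbf G^\vee:\operatorname{Ad}(\lambda(w))y=|w|y\text{ for all }w\in W_F\}.$$

A local Langlands correspondence attaches a simple equivariant perverse sheaf $P(\pi)$ on $V_\lambda$ to each irreducible representation $\pi$ with infinitesimal parameter $\lambda$. Let $C_\psi$ be the orbit of $e_1$ under the centralizer of $\lambda$. Write $m_C(P)$ for the multiplicity of the conormal bundle of $C$ in the characteristic cycle of $P$. The *microlocal Arthur packet*, or ABV-packet, is
$$\Pi_\psi=\{\pi:m_{C_\psi}(P(\pi))>0\};$$
see [ABV, Vo, CFMMX]. Arthur's conjectures [Ar] predict that its members are unitary. Nothing in the definition makes this evident.

### 1.2. Previous results

Over $\mathbb R$, Arancibia Robert and Mezo [AM] proved unitarity for unitary groups by identifying microlocal packets with endoscopic packets, following [AAM]. The general real case is proved in [AIMV].

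Over p-adic fields the best results were as follows.

* For $GL_n$, microlocal and Arthur packets agree [CR], so they are unitary.
* Ciubotaru and Okada [CO] prove agreement for unramified parameters of split $SO_{2n+1}$ when $p\ge 6n+4$.
* Cunningham, Hazeltine, Liu, Lo, Ray and Xu [CHLLRX] prove agreement for quasisplit classical groups and their pure inner forms, assuming a twisted Kazhdan–Lusztig hypothesis for $GL_N$. They note that this hypothesis is known for unipotent representations.
* For unipotent representations, unitarity is known when one $SL_2$ factor acts trivially. The packet is then tempered or Aubert dual to a tempered packet; see [CMO, CO].
* For exceptional groups, [CO] computes the packets with real infinitesimal character. In low rank these can be compared with known unitary duals, such as those in [Mu, Ci].

To my knowledge, unitarity was open in general when both $SL_2$ factors are nontrivial, in particular for $E_7$ and $E_8$.

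### 1.3. New results

Let $G$ be a connected complex reductive group and $\psi:SL_2\times SL_2\to G$ an algebraic homomorphism. Put
$$h=h_1+h_2,\qquad G_0=Z_G(h),\qquad V=\{y\in\mathfrak g:[h,y]=2y\},\qquad C_\psi=G_0e_1.$$
Lusztig attaches a graded Hecke algebra $\mathbb H$, with central parameter $r$, to each cuspidal datum of $G$. Each simple $\mathbb H/(r-1)$-module $I$ with central character $h$ corresponds to a simple $G_0$-equivariant perverse sheaf $P_I$ on $V$.

**Theorem A.** *For every $G$, every cuspidal datum and every $\psi$, if $m_{C_\psi}(P_I)>0$, then $I$ is unitary.*

For unipotent representations we use the Langlands correspondence of Lusztig [L5, L6], as extended by Solleveld [S2].

**Theorem B.** *Let $\mathbf G$ be a connected reductive $F$-group that splits over an unramified extension. For every Arthur parameter $\psi$ that is trivial on inertia, all representations of $\mathbf G(F)$ in $\Pi_\psi$ are unitary.*

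There is no restriction on $p$, the inner form, or the two $SL_2$ factors. Theorem B does not cover ramified parameters. To apply Theorem A to those, one needs a Langlands correspondence through Hecke algebras that preserves unitarity.

### 1.4. Method

We take one idea from [AM], which builds on [ABV, AAM]: a packet is computed by pairing standard modules with constructible sheaves. Our proof also resembles [AM] in that a symmetry of the parameter space is lifted canonically to sheaves, and its action on the microlocal stalk at the Arthur covector is determined.

In [AM] the symmetry is the involution defining twisted endoscopy. We use instead an antiholomorphic symmetry $c$, which exists for every $(G,\psi)$. The proof has three steps.

1. Equivariant vanishing cycles give an $\mathbb H$-module containing the packet (§3).
2. The symmetry $c$ acts unipotently on the microlocal stalk (§4). We prove this using Nahm's equations.
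3. Step 2 converts the Hodge–Riemann relations (§5) into a positive invariant form (§6).

Several further ideas are borrowed. Deducing unitarity from Hodge theory and a parity condition is modelled on the real case [ALTV, DV]. Section 5 adapts local Hodge theory [BL, Wi] to vanishing cycles. Lemma 4.3 is an elementary substitute for Bielawski's hyperkähler slices [Bi2]. A connection between Nahm's equations and Hecke algebras was suggested in [AB].

## 2. Graded Hecke algebras

Sheaves have complex coefficients. In proving Theorem A we may assume that $G$ is semisimple. Indeed, the connected centre contributes a polynomial tensor factor to $\mathbb H$, whose generators act by zero at central character $h$.

Let $\mathcal N\subset\mathfrak g$ be the nilpotent cone. The group $G\times\mathbb C^\times$ acts by $(g,t)y=t^{-2}\operatorname{Ad}(g)y$.

A cuspidal datum consists of a Levi subgroup $L$, a nilpotent $L$-orbit $O_L$, and an irreducible cuspidal local system $\mathcal E$ on $O_L$. Choose a parabolic $Q$ with Levi factor $L$ and nilradical $\mathfrak n$. Let $\mathcal K$ be the direct image of the intersection complex defined by $\mathcal E$ under the projective map
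$$G\times_Q(\overline{O_L}+\mathfrak n)\to\mathcal N .$$
Put $\mathfrak a=\operatorname{Lie}Z(L)$ and $W=N_G(L)/L$. We use the following results of Lusztig.

**(L1)** [L1, §6]. The complex $\mathcal K$ is a semisimple perverse sheaf. Its multiplicity spaces are summands of the top-degree compactly supported cohomology of the fibres, with coefficients induced by $\mathcal E$.

**(L2)** [L2; L3, §8; S1, §1]. The group $W$ is the Weyl group of a root system spanning $\mathfrak a^*$. The graded algebra
$$\mathbb H=\operatorname{Ext}^*_{G\times\mathbb C^\times}(\mathcal K,\mathcal K)$$
equals $\mathbb C[W]\otimes S(\mathfrak a^*)\otimes\mathbb C[r]$ as a vector space. Here $W$ has degree zero and $r$ is the central generator of $H^2_{\mathbb C^\times}(\mathrm{pt})$. The space $\mathfrak a^*$ acts in degree two by equivariant Chern classes of line bundles on $G/Q$. For simple roots $\alpha$ the cross relation is
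$$\xi s_\alpha-s_\alpha\, s_\alpha(\xi)=k_\alpha\,\xi(\alpha^\vee)\,r,\qquad k_\alpha\in\mathbb Z_{>0}.$$

**(L3)** [L2, §8; L3, §§8, 10; L4; S1, Theorems C and D]. Let $T=\{(t^h,t)\}\subset G\times\mathbb C^\times$, so that $\mathcal N^T=V$. For $y\in V$, the module $H_T^*(i_y^!\mathcal K)$ is free over $\mathbb C[r]$. It lies in degrees of one parity, independent of $y$. The standard module $E_y=H_T^*(i_y^!\mathcal K)/(r-1)$ satisfies
$$[E_y:I]=(-1)^{\dim\operatorname{supp}P_I}\,\chi(i_y^!P_I).\tag{1}$$

Some conventions replace $P_I$ by its Verdier dual. This changes neither (1) nor the characteristic cycle.

For $\xi\in\mathfrak a^*$ define Drinfeld's generator
$$\tilde\xi=\xi-\frac r2\sum_{\alpha>0}k_\alpha\,\xi(\alpha^\vee)s_\alpha .$$
These elements satisfy the standard relations
$$w\tilde\xi w^{-1}=\widetilde{w(\xi)},\qquad[\tilde\xi,\tilde\eta]\in r^2\mathbb C[W].\tag{2}$$

For $r_0>0$, an $\mathbb H/(r-r_0)$-module is *unitary* if it has a positive definite Hermitian form for which $W$ is unitary and every $\tilde\xi$, $\xi\in\mathfrak a_{\mathbb R}^*$, is skew-adjoint. This is the star operation coming from p-adic groups [BM, BC]. Rescaling by the grading reduces to $r_0=1$.

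**Lemma 2.1.**

(a) *Let $\iota$ be a graded algebra automorphism of $\mathbb H$ with $\iota(r)=-r$ that induces the identity on $\mathbb H/r\mathbb H$. Then $\iota$ fixes $W$ and every $\tilde\xi$.*

(b) *Let $\dagger$ be a graded conjugate-linear anti-automorphism fixing $r$ and $\mathfrak a^*_{\mathbb R}$. Then $w^\dagger=w^{-1}$ for $w\in W$, and $\tilde\xi^\dagger=\tilde\xi$ for real $\xi$.*

*Proof.* (a) For degree reasons, $\iota$ fixes $W$ and
$$\iota(\tilde\xi)=\tilde\xi+r\sum_w d_w(\xi)w$$
for some linear forms $d_w$. Apply $\iota$ to (2), reading the second relation modulo $r^2$. This gives
$$d_{vwv^{-1}}(v\xi)=d_w(\xi),\qquad d_w(\xi)(w\eta-\eta)=d_w(\eta)(w\xi-\xi).$$
If $d_w\ne0$, these identities imply
$$\operatorname{im}(w-1)\subset\ker d_w\subset\ker(w-1).$$
Since $w$ has finite order, $w=1$. Finally, $d_1$ is $W$-invariant, hence zero.

(b) Modulo $r$ we have $\xi w^\dagger=w^\dagger\, w(\xi)$ for real $\xi$. Hence $w^\dagger\in\mathbb Cw^{-1}$. Apply $\dagger$ to the cross relation. Since $k_\alpha$ is real and nonzero, we get $s_\alpha^\dagger=s_\alpha$. Both assertions follow. ∎

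## 3. A module containing the packet

Let $\langle\,,\rangle$ be the Killing form. Define
$$S=e_1+\mathfrak g^{f_1},\qquad \ell(y)=\frac{\langle f_2,y\rangle}{\langle f_2,e_2\rangle},\qquad S^+=\{y\in S:\operatorname{Re}\ell(y)>0\}.$$
If $e_2=0$, put $\ell=0$. The torus $T$ preserves $S$ and $\ell$, and fixes $e_1$.

The Slodowy slice $S$ is transverse to all $G$-orbits. Hence $\mathcal F=\mathcal K|_S[-\operatorname{codim}S]$ is perverse. So is its sheaf of vanishing cycles [KS, §8.6, §10.3],
$$\mathcal P=\phi_\ell\mathcal F=R\Gamma_{\{\operatorname{Re}\ell\le0\}}(\mathcal F)|_{\ell=0}.$$
By functoriality, $\mathbb H$ acts on
$$\widetilde M=H_T^*(\mathcal P),\qquad M=\widetilde M/(r-1)\widetilde M.$$
This action commutes with monodromy and preserves the parity of degrees.

**Lemma 3.1.** *The sheaf $\mathcal P$ is supported on $S_0=e_1+(\mathfrak g^{f_1}\cap\mathfrak g^{f_2})$, on which all $T$-weights at $e_1$ are negative. Moreover,*
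$$\widetilde M=H_T^*(\mathcal P_{e_1})=H_T^*(S,S^+;\mathcal F),\tag{3}$$
*and the square of the monodromy is the identity on $\widetilde M$.*

*Proof.* For each nilpotent orbit $O$, the Kirillov–Kostant form restricts to a symplectic form on $S\cap O$ [GG, §3]. Up to a scalar, the Hamiltonian vector field of $\ell$ is $y\mapsto[f_2,y]$. So all stratified critical points of $\ell$ lie in $S_0$, and so does the support of $\mathcal P$.

The weights on $\mathfrak g^{f_1}\cap\mathfrak g^{f_2}$ have the form $-2-a-b$ with $a,b\ge0$. Contraction by $T$ gives the first equality in (3).

The action $y\mapsto t^2\operatorname{Ad}(t^{-h_1})y$, $t>0$, contracts $S$ to $e_1$. It commutes with $T$ and preserves $S^+$, and $\mathcal F$ is equivariant for it. This gives the second equality.

Finally, $\operatorname{Ad}\exp(i\theta h_2/2)$ preserves $S$, commutes with $T$, and multiplies $\ell$ by $e^{i\theta}$. The monodromy on (3) is therefore induced by $\psi(1,-1)$, whose square is $1$. ∎

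**Proposition 3.2.** *In the Grothendieck group of finite-dimensional $\mathbb H$-modules,*
$$[M^{\rm even}]-[M^{\rm odd}]=\sum_I\pm\, m_{C_\psi}(P_I)\,[I].$$
*In particular, every $I$ with $m_{C_\psi}(P_I)>0$ is a constituent of $M$.*

*Proof.* Write $\mathfrak g_j$ for the $j$-eigenspace of $\operatorname{ad}h$. For $y\in S\cap V$, take the degree-two part of $\mathfrak g=[\mathfrak g,y]+\mathfrak g^{f_1}$. This shows that $S\cap V$ is transverse to all $G_0$-orbits. At $e_1$ the sum is direct, so $S\cap V$ is a normal slice to $C_\psi$.

For a $G_0$-orbit $C\subset V$, choose $y_C\in C$ and put
$$n_C=\chi(S\cap C)-\chi(S^+\cap C).$$
After inverting $r$, the localization theorem identifies (3) with cohomology with supports in $S^T=S\cap V$. Filter this set by its intersections with the orbits $C$. On each piece the coefficients are a local system of $\mathbb H$-modules. Up to an even shift, its fibre is $H_T^*(i_{y_C}^!\mathcal K)[r^{-1}]$. Taking Euler characteristics gives
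$$[M^{\rm even}]-[M^{\rm odd}]=\pm\sum_Cn_C[E_{y_C}].$$
The same filtration gives
$$\chi\,H^*(S\cap V,S^+\cap V;P_I)=\sum_Cn_C\,\chi(i_{y_C}^!P_I).\tag{4}$$
By (1), it remains to show that (4) equals $\pm m_{C_\psi}(P_I)$.

The conormal space to $C_\psi$ at $e_1$ is $\mathfrak g_{-2}^{e_1}$, which contains $f_2$. All $h_1$-weights on it are nonnegative, so all $h_2$-weights are at most $-2$. Applying $\mathfrak{sl}_2$-theory to the second triple acting on $\mathfrak g^{e_1}$, we get
$$[\mathfrak g_0^{e_1},f_2]=\mathfrak g_{-2}^{e_1}.$$
Thus $(e_1,f_2)$ has an open orbit in the conormal bundle, as observed in [CFMMX]. It is therefore a nondegenerate covector.

By the contraction in Lemma 3.1, the cohomology in (4) is the normal Morse group of $P_I$ at this covector. For a perverse sheaf this group lies in one degree and has dimension $m_{C_\psi}(P_I)$ [GM, KS]. ∎

## 4. An antiholomorphic symmetry

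Choose a maximal compact subgroup $U\subset G$ containing $\psi(SU_2\times SU_2)$. Let $\sigma$ be the conjugation of $G$ with fixed group $U$. Put
$$\mathsf j=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad c=\operatorname{Ad}\psi(\mathsf j,\mathsf j)\circ\sigma .$$
The map $c$ is antiholomorphic and fixes all of $e_i,h_i,f_i$. Hence $c(S)=S$, $\ell\circ c=\bar\ell$, and $c(S^+)=S^+$. It is compatible with the automorphism $(g,t)\mapsto(c(g),\bar t)$ of $G\times\mathbb C^\times$, which preserves $T$.

This section proves the following.

**Proposition 4.1.** *There is an equivariant isomorphism $c^*\mathcal K\cong\mathcal K$ such that:*

(a) *the induced automorphism of $\mathbb H$ sends $r$ to $-r$ and fixes $W$ and every $\tilde\xi$;*

(b) *the induced automorphism of $H^*(S,S^+;\mathcal F)$ is unipotent.*

All these maps are complex-linear on coefficients.

### 4.1. Nahm's equations

Let $(\mathsf e,\mathsf h,\mathsf f)$ be the standard triple of $\mathfrak{sl}_2$. Put
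$$\tau_1=\frac{\mathsf h}{2i},\qquad\tau_2=\frac{\mathsf e-\mathsf f}{2},\qquad\tau_3=\frac{\mathsf e+\mathsf f}{2i}.$$
We identify a triple $N=(N_1,N_2,N_3)\in\mathfrak u^3$ with the linear map $\mathfrak{su}_2\to\mathfrak u$ sending $\tau_j$ to $N_j$. Nahm's equations are
$$N_1'=-[N_2,N_3],\qquad N_2'=-[N_3,N_1],\qquad N_3'=-[N_1,N_2].$$
They are invariant under $U$ and under the rotations $R_qN=N\circ\operatorname{Ad}(q)^{-1}$, $q\in SU_2$. With $\alpha=iN_1$ and $\beta=N_2+iN_3$, they imply $\beta'=-[\alpha,\beta]$.

Let $\rho:SU_2\to U$ be a homomorphism, with triple $(e_\rho,h_\rho,f_\rho)$ and slice $S_\rho=e_\rho+\mathfrak g^{f_\rho}$. Consider solutions on $(0,\infty)$ such that $tN(t)\to d\rho$ as $t\to0$, and $tN(t)$ converges as $t\to\infty$. The latter limit is a Lie algebra homomorphism, so it determines a nilpotent orbit $O$. Denote this space of solutions by $\mathcal M(\rho,O)$.

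We use Kronheimer's description of these spaces [Kr]; see also [Bi1, Bi2] and [GW, §3].

**(K1)** For $N\in\mathcal M(\rho,O)$ there is a unique solution $\gamma$ of $\gamma'=-\alpha\gamma$ such that $\gamma(t)t^{h_\rho/2}\to1$ as $t\to0$ and the constant
$$y=\operatorname{Ad}(\gamma(t))^{-1}\beta(t)$$
lies in $S_\rho$. The map $N\mapsto y$ is a diffeomorphism $\mathcal M(\rho,O)\to S_\rho\cap O$, and $\gamma(1)$ depends continuously on $N$. If $\rho$ is trivial, then $N$ extends smoothly to $t=0$ and $y=\beta(0)$.

**(K2)** The space $\mathcal M(\rho,O)$ is hyperkähler, and its first complex structure is that of $S_\rho\cap O$. The centralizer $Z_U(\rho)$ acts with moment maps
$$\mu_j=\lim_{t\to0}\operatorname{pr}N_j(t),$$
where $\operatorname{pr}$ is orthogonal projection to its Lie algebra. Moreover, $\mu_2+i\mu_3=\operatorname{pr}(y)$.

With these signs, $t\mapsto\langle\xi,i\mu_1(\exp(t\xi)y)\rangle$ is nondecreasing for $\xi\in i\operatorname{Lie}Z_U(\rho)$. The sign can be checked on the $SL_2$ solutions $N_j=\tau_j/(t+t_0)$.

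For trivial $\rho$, (K1) transports the rotations $R_q$ to an action of $SU_2$ on $\mathcal N$. This action preserves each orbit, commutes with $U$, and satisfies $R_{\mathsf j}=\sigma$.

**Lemma 4.2.** *This action is continuous on all of $\mathcal N$.*

*Proof.* Let $\mathcal I\subset\mathfrak u^3$ be the set of initial values of the solutions with trivial $\rho$. The map $\mathcal I\to\mathcal N$, $N(0)\mapsto\beta(0)$, is a continuous bijection. It suffices to show that it is proper.

Nilpotence gives $\langle\beta,\beta\rangle=0$, so $|N_2|=|N_3|$. By rotation, $|N_1|=|N_2|=|N_3|$. It therefore suffices to show that $\mathcal I$ is closed.

Consider the closed cone of triples with three equal norms and $N_2+iN_3$ nilpotent. It contains no nonzero commuting triple, because for such a triple $N_2+iN_3$ is semisimple. By compactness, there is $\delta>0$ such that $|N'|\ge\delta|N|^2$ for all our solutions.

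For a nonzero solution, $u=|N|^2$ satisfies
$$u''=6|N'|^2\ge6\delta^2u^2,\qquad u(t)\to0\quad(t\to\infty).$$
Thus $u'\le0$ and $u'\to0$. Integrating gives $(u')^2\ge4\delta^2u^3$, so $(u^{-1/2})'\ge\delta$. Consequently
$$|N(t)|\le\min\bigl(|N(0)|,\,1/(\delta t)\bigr).$$

A limit of points of $\mathcal I$ is therefore the initial value of a solution on $[0,\infty)$ with the same bound. As a function of $\log t$, the triple $tN(t)$ is a bounded gradient trajectory of the polynomial $\frac12|A|^2-(A_1,[A_2,A_3])$. It converges by Łojasiewicz's theorem. Hence the limit point belongs to $\mathcal I$. ∎

Now take $\rho=\psi(\cdot,1)$ and $Y=S\cap O$. The formula
$$N\longmapsto\operatorname{Ad}\psi(q,q)\circ N\circ\operatorname{Ad}(q)^{-1}\tag{5}$$
preserves the pole $d\rho$. It therefore defines an action $q*y$ of $SU_2$ on $Y$. For solutions without a pole, the same formula defines an action $q\star y$ on $\mathcal N$. The inclusion $Y\subset\mathcal N$ need not intertwine these actions.

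For $q=\mathsf j$, formula (5) sends $(\alpha,\beta,\gamma)$ to $(c\alpha,c\beta,c\gamma)$. Thus $\mathsf j$ acts as $c$ in both actions.

### 4.2. An invariant model for the Milnor fibre

**Lemma 4.3.** *The set $Y^+=S^+\cap O$ contains a subset $Z$ that is stable under $*$ and whose inclusion in $Y^+$ is a homotopy equivalence.*

*Proof.* We may assume $e_2\neq0$, since otherwise $Y^+$ is empty. Let the second $SL_2$ act on $Y$, and project the moment maps to its Lie algebra. Write $\mu_j=\sum_kA_{jk}\tau_k$. The action $*$ conjugates the real $3\times3$ matrix $A$ by rotations. Hence the following set is stable:
$$Z=\{y:A=A^{\mathsf T},\quad B:=(\operatorname{tr}A)1-A\text{ is positive definite},\quad\det B=2\}.$$

*Equations for $Z$.* Write
$$\mu_2+i\mu_3=\begin{pmatrix}z&\ell\\v&-z\end{pmatrix},\qquad i\mu_1=\begin{pmatrix}m/2&\bar\nu\\ \nu&-m/2\end{pmatrix},\qquad d=z^2+\ell v.$$
By (K2), the upper right entry of the first matrix is our function $\ell$, and $d$ is $SL_2$-invariant. We have
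$$2\ell=A_{22}+A_{33}+i(A_{32}-A_{23}),\qquad 2v=A_{33}-A_{22}-i(A_{23}+A_{32}),$$
$$2z=A_{31}-iA_{21},\qquad2\nu=A_{13}-iA_{12},\qquad m=A_{11}.$$
So $A$ is symmetric exactly when $\ell$ is real and $\nu=z$. In that case $B_{11}=2\ell$. If $\ell>0$, the Schur complement of $B_{11}$ has eigenvalues
$$m+\ell-\frac{|z|^2}{\ell}\pm\frac{|d|}{\ell}.$$
Thus $Z$ is defined by
$$\ell\in\mathbb R_{>0},\qquad\nu=z,\qquad m+\ell-\frac{|z|^2}\ell=\frac{\sqrt{\ell+|d|^2}}\ell .\tag{6}$$

*A product decomposition.* The circle generated by $ih_2$ deformation retracts $Y^+$ onto $Y_{>0}=\{y:\ell(y)\in\mathbb R_{>0}\}$. Put
$$Y_0=\{\ell=1,\ z=0\},\qquad D=\left\{\begin{pmatrix}a&0\\ \zeta/a&1/a\end{pmatrix}:a>0,\ \zeta\in\mathbb C\right\}.$$
For $g\in D$ and $y_0\in Y_0$, the point $gy_0$ has $\ell=a^2$ and $z=-\zeta$. Hence $D\times Y_0\to Y_{>0}$ is a homeomorphism. Since $D$ is contractible, it suffices to show that $Z$ is the graph of a continuous map $Y_0\to D$.

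*A convex function.* Fix $y_0\in Y_0$ and identify $D$ with the hyperbolic space $SU_2\backslash SL_2(\mathbb C)$. Let $\kappa$ be the Kempf–Ness function of the moment map $\mu_1$, defined by $\kappa(1)=0$ and
$$\frac d{dt}\Big|_{t=0}\kappa(\exp(t\xi)g)=\operatorname{Re}\operatorname{tr}\bigl(\xi\, i\mu_1(gy_0)\bigr).$$
It is geodesically convex. With $\epsilon_1,\epsilon_2$ the standard basis of $\mathbb C^2$, set
$$\Phi(g)=\kappa(g)+\frac12|g\epsilon_1|^2+\frac12\int_0^{|g\epsilon_2|^2}\sqrt{x^{-1}+|d|^2}\,dx .$$

Along a nonconstant geodesic, $|g\epsilon_j|^2$ has the form $b_1e^{\omega t}+b_2e^{-\omega t}$, where $\omega>0$ and $b_1,b_2\ge0$ are not both zero. This function has positive second derivative and convex logarithm. The integral is an increasing convex function of $\log|g\epsilon_2|^2$. Hence $\Phi$ has positive definite Hessian.

The last two terms of $\Phi$ sum to at least $\frac12|g\epsilon_1|^2+|g\epsilon_2|$, which grows exponentially with the distance from $1$. The convex function $\kappa$ decreases at most linearly with that distance. So $\Phi$ has exactly one critical point. This point is nondegenerate, so it depends continuously on $y_0$.

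Finally, for $g\in D$ we have
$$|g\epsilon_1|^2=\ell+|z|^2/\ell,\qquad |g\epsilon_2|^2=1/\ell.$$
Left multiplication by $\exp(t\zeta\mathsf f)$ fixes $\ell$ and replaces $z$ by $z-t\zeta\ell$. Left multiplication by $\exp(t\mathsf h/2)$ fixes $z$ and replaces $\ell$ by $e^t\ell$. The corresponding derivatives of $\Phi$ are
$$\operatorname{Re}\bigl(\zeta(\bar\nu-\bar z)\bigr),\qquad \frac12\left(m+\ell-\frac{|z|^2}\ell-\frac{\sqrt{\ell+|d|^2}}\ell\right).$$
They vanish for all $\zeta$ exactly when (6) holds. So $Z$ is the required graph. ∎

### 4.3. Proof of Proposition 4.1

Put $q_s=\exp(s\pi\tau_2)$ for $0\le s\le1$, so that $q_1=\mathsf j$. By Lemma 4.2, $y\mapsto q_s\star y$ is an orbit-preserving isotopy of $\mathcal N$ from the identity to $c$.

Let $\mathcal G$ be a complex constructible with respect to the orbits. Its pullback under this isotopy has constant cohomology along each interval $[0,1]\times\{y\}$. It is therefore pulled back from $\mathcal N$ [KS, §2.7]. This gives an isomorphism
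$$\theta_{\mathcal G}:c^*\mathcal G\cong\mathcal G,$$
natural in $\mathcal G$ and compatible with shifts. On a local system on an orbit, it is given by parallel transport along the isotopy.

**Part (a).** Both $c^*\mathcal K$ and $\mathcal K$ are equivariant perverse sheaves for the connected group $G\times\mathbb C^\times$. So $\theta_{\mathcal K}$ is automatically equivariant. It induces a graded automorphism $\iota$ of $\mathbb H$. Since $t\mapsto\bar t$ inverts the unit circle, $\iota(r)=-r$.

By the Gysin sequence, $\mathbb H/r\mathbb H$ embeds in $\operatorname{Ext}^*_U(\mathcal K,\mathcal K)$. Up to homotopy with fixed endpoints, our isotopy is $R_{q_s}$ followed by $\operatorname{Ad}\psi(q_s,q_s)$. The first is $U$-equivariant, so it acts trivially on this Ext algebra. The second also acts trivially, because inner automorphisms act trivially on equivariant Ext groups. Hence $\iota$ is the identity modulo $r$, and Lemma 2.1(a) applies.

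**Part (b).** The complex $\mathcal K$ is built by finitely many cones and shifts from complexes $Rj_*\mathcal L$, where $j:O\hookrightarrow\mathcal N$ is an orbit and $\mathcal L$ is a $G$-equivariant local system. Restriction to $S$ commutes with these direct images, because $G\times S\to\mathfrak g$ is smooth.

Unipotence passes through long exact sequences. It therefore suffices to show that $c$, lifted by $\theta$, acts trivially on $H^*(Y,\mathcal L)$ and $H^*(Y^+,\mathcal L)$.

For $y\in O$, let $p_y:\mathcal L_y\to\mathcal L_{cy}$ be parallel transport along $q_s\star y$. For $y\in Y$, let $p'_y$ be parallel transport along $q_s*y$. We claim that $p'_y=p_y$.

Write $g_*:\mathcal L_y\to\mathcal L_{gy}$ for the equivariant structure. Then
$$p_{gy}\circ g_*=c(g)_*\circ p_y\qquad(g\in G).\tag{7}$$
Indeed, both sides are morphisms of local systems on the connected space $G\times O$, and they agree at $g=1$.

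For $y\in Y$, let $g_y=\gamma(1)$ as in (K1). The map $y\mapsto g_yy=\beta(1)$ corresponds to the translation $N(t)\mapsto N(t+1)$. It therefore intertwines $*$ with $\star$. Since $g_y$ is continuous and $g_{cy}=c(g_y)$, we obtain
$$p_{g_yy}\circ(g_y)_*=c(g_y)_*\circ p'_y.$$
Comparison with (7) proves the claim.

Thus the lifted map $c$ is the endpoint of the isotopy $q_s*{}$, lifted by parallel transport. It acts trivially on the cohomology of every $*$-stable subset of $Y$, in particular on that of $Y$ and $Z$. By Lemma 4.3, restriction $H^*(Y^+,\mathcal L)\to H^*(Z,\mathcal L)$ is an isomorphism. It commutes with $c$, which completes the proof. ∎

## 5. Hodge–Riemann relations

We use the following consequence of Saito's direct image theorem [Sa, 5.3.1 and 5.3.4].

**(S)** Let $g:\overline X\to\mathbb A^1$ be projective, $\eta$ a relatively ample class, and $\mathcal G$ a polarized pure Hodge module. Let $A^*$ be the summand of $H^*(\phi_g\mathcal G)$ belonging to an open and closed part of the support. Then $\eta^j:A^{-j}\to A^j$ is bijective for $j\ge0$. If the monodromy on $A^*$ is semisimple, each of its eigenspaces in $A^j$ is a pure Hodge structure, and the induced pairing satisfies the Hodge–Riemann relations.

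Indeed, Saito polarizes the associated graded of the monodromy filtration, and this filtration is trivial when the monodromy is semisimple.

We use the Hodge–Riemann relations in the following form, with a sesquilinear pairing. Fix a monodromy eigenvalue and a parity of $j$. There is a constant $\varepsilon\neq0$ such that
$$\varepsilon(-1)^p\langle a,\eta^ja\rangle>0\tag{8}$$
for every nonzero primitive $a\in A^{-j}$ of type $(p,p')$. Different Hodge types are orthogonal.

The local system $\mathcal E$ has finite monodromy. It is therefore a summand of the complexification of a polarized rational variation of type $(0,0)$. Applying Saito's theory and taking this summand makes $\mathcal K$ a polarized pure Hodge module with complex coefficients. By transversality, so is $\mathcal F$.

The polarization of $\mathcal K$ is equivariant and defines an adjoint operation on $\mathbb H$. Real Chern classes are self-adjoint. Lemma 2.1(b) therefore gives
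$$w^\dagger=w^{-1},\qquad r^\dagger=r,\qquad\tilde\xi^\dagger=\tilde\xi\quad(\xi\in\mathfrak a_{\mathbb R}^*).\tag{9}$$

By (L1), each multiplicity space of $\mathcal K$ has a single Hodge type. Hence $W$ acts by morphisms of type $(0,0)$. Chern classes have type $(1,1)$. It follows that $r$ and $\tilde\xi$ act with type $(1,1)$ on $\widetilde M$. Here the mixed Hodge structure on $\widetilde M$ is defined by the usual finite-dimensional approximations to the Borel construction.

**Proposition 5.1.** *There are finite-dimensional sub-Hodge structures $M_k\subset\widetilde M^k$, almost all zero, and sesquilinear forms $B_k$ on them, with the following properties.*

(a) *$\widetilde M=\mathbb C[r]\otimes\bigoplus_kM_k$, and the natural map $M_k\to H^k(S,S^+;\mathcal F)$ is bijective.*

(b) *Each $M_k$ is stable under $W$ and monodromy, and $B_k$ is $W$-invariant. Distinct monodromy eigenspaces and Hodge types are orthogonal. On type $(p,p')$, the form $\varepsilon(-1)^pB_k$ is positive definite, where $\varepsilon$ depends only on the monodromy eigenvalue and the parity of $k$.*

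(c) *For $\xi\in\mathfrak a^*_{\mathbb R}$ and $a\in M_k$,*
$$\tilde\xi a=\xi^+a+r^2\xi^-a,\qquad \xi^\pm a\in M_{k\pm2}.$$
*The operator $\xi^+$ has type $(1,1)$, and*
$$B_{k+2}(\xi^+a,b)=B_k(a,\xi^-b)\qquad(b\in M_{k+2}).$$

*Proof.* **Step 1: a projective model.** Regard $S$ as a $T$-representation with origin $e_1$. Let $S_-$ be the sum of its negative weight spaces, so that $S_0\subset S_-$. Take $n$ large and let $T$ act on $\mathbb C^n$ with weight $-1$.

Let $\Omega\subset S\times\mathbb C^n$ be the set of points with nonzero component in $S_-\oplus\mathbb C^n$. The quotient $X=\Omega/T$ is affine over a weighted projective space. It is thus a quasi-projective orbifold, on which $r$ is a nonzero real multiple of an ample class. The function $\ell$ descends to $X$.

The complex $\mathcal F\boxtimes\mathbb C_{\mathbb C^n}[n-1]$ descends to a polarized Hodge module $\mathcal F_X$. Locally, this descent restricts to a slice and takes invariants under a finite group. In particular it commutes with vanishing cycles. By Lemma 3.1, $\phi_\ell\mathcal F_X$ is supported on the projective variety $((S_0\times\mathbb C^n)\smallsetminus0)/T$. Put
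$$\Lambda^k=H^{k-n+1}(\phi_\ell\mathcal F_X)=H_T^k\bigl((S_0\times\mathbb C^n)\smallsetminus0,\ \mathcal P\boxtimes\mathbb C\bigr).$$

The space $\Lambda^*$ is an $\mathbb H$-module. The polarization induces pairings
$$\langle\,,\rangle:\Lambda^k\times\Lambda^{2n-2-k}\to\mathbb C.$$
By functoriality of Verdier duality and vanishing cycles, adjoints for these pairings are given by (9).

The costalk of the perverse sheaf $\mathcal P$ lies in nonnegative degrees. Hence the restriction map
$$\widetilde M^k\to\Lambda^k\tag{10}$$
is bijective for $k\le2n-2$. It is compatible with $\mathbb H$, monodromy and Hodge structures.

**Step 2: Lefschetz decomposition.** Embed $X$ in a projective space using a multiple of its ample class. Let $\overline X\to\mathbb A^1$ be the closure of the graph of $\ell$, and take the intermediate extension of $\mathcal F_X$.

The support of $\phi_\ell\mathcal F_X$ is compact and misses the closed set $\overline X\smallsetminus X$. It is therefore an open and closed part of the support of the vanishing cycles on $\overline X$. So (S) applies to $\Lambda^*$, with middle degree $n-1$.

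In particular, $r$ satisfies hard Lefschetz. By (10) and Lemma 3.1, the monodromy squares to one in degrees at most $n-1$. By hard Lefschetz it does so in all degrees. Hence (8) holds. Replacing the ample class by $r$ only changes $\varepsilon$ for each parity.

Multiplication by $r$ is injective on $\widetilde M^k$ for $k\le n-2$. Since $n$ is arbitrary, it is injective on $\widetilde M$. The Gysin sequence then gives
$$\widetilde M/r\widetilde M=H^*(\mathcal P_{e_1})=H^*(S,S^+;\mathcal F).$$
This space is finite-dimensional and lies in nonpositive degrees.

Now fix $n$. For $k\le0$ define
$$M_k=\ker(r^{n-k}:\Lambda^k\to\Lambda^{2n-k}),\qquad B_k(a,b)=\langle a,r^{n-1-k}b\rangle .$$
There are no primitive classes in positive degrees, and we put $M_k=0$ for $k>0$. The Lefschetz decomposition proves (a), and (8) and (9) prove (b).

**Step 3: the action of $\tilde\xi$.** For $a\in M_k$ we have $r^{n-k}\tilde\xi a=0$ in $\Lambda^*$. By hard Lefschetz, $r^{n-k}$ is injective on $r^iM_{k+2-2i}$ when $i>2$. Therefore
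$$\tilde\xi a=\xi^+a+r\,\xi^0a+r^2\xi^-a,$$
with $\xi^+a\in M_{k+2}$, $\xi^0a\in M_k$ and $\xi^-a\in M_{k-2}$. The Lefschetz decomposition respects Hodge structures, so $\xi^+$ has type $(1,1)$.

Let $c$ act on $\mathbb C^n$ by complex conjugation. It preserves $\{\operatorname{Re}\ell\le0\}$, so Proposition 4.1 gives linear automorphisms $c^*$ of $\widetilde M$ and $\Lambda^*$, compatible with (10). They anticommute with $r$ and commute with $\tilde\xi$. In particular they preserve each $M_k$, and
$$c^*\xi^0=-\xi^0c^*\quad\text{on }M_k .$$
By (a) and Proposition 4.1(b), $c^*$ is unipotent on $M_k$. But $\xi^0$ maps its generalized $1$-eigenspace into its generalized $(-1)$-eigenspace. Hence $\xi^0=0$.

Finally, let $b\in M_{k+2}$. Self-adjointness gives
$$\langle\xi^+a+r^2\xi^-a,\ r^{n-3-k}b\rangle=\langle a,\ r^{n-3-k}(\xi^+b+r^2\xi^-b)\rangle .$$
The term containing $\xi^-a$ vanishes because $b$ is primitive. The term containing $\xi^+b$ vanishes because $\xi^+b$ is primitive. What remains is the identity in (c). ∎

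## 6. Proof of Theorem A

By Proposition 5.1(a), $M=\bigoplus_kM_k$. Define a Hermitian form on $M$ by making distinct degrees, monodromy eigenspaces and Hodge types orthogonal, and putting
$$(a,b)=\varepsilon(-1)^pB_k(a,b)$$
on type $(p,p')$ in $M_k$. By Proposition 5.1(b), this form is positive definite and $W$-invariant.

Let $\xi$ be real. The operator $\xi^+$ preserves the monodromy eigenvalue and the parity of $k$, and it raises $p$ by one. Proposition 5.1(c) therefore gives
$$(\xi^+a,b)=-(a,\xi^-b).$$
At $r=1$ we have $\tilde\xi=\xi^++\xi^-$, so $\tilde\xi$ is skew-adjoint.

Thus $M$ is unitary, and so are all its constituents. By Proposition 3.2, these include every $I$ with $m_{C_\psi}(P_I)>0$. ∎

## 7. Proof of Theorem B

**Adjoint groups.** First let $\mathbf G$ be absolutely simple and adjoint. Let $q_F$ be the residue cardinality, choose $\mathrm{Fr}\in W_F$ with $|\mathrm{Fr}|=q_F$, and put $s=\psi(\mathrm{Fr},1,1)$.

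Since $\mathbf G^\vee$ is simply connected, Steinberg's theorem shows that $G=Z_{\mathbf G^\vee}(s)$ is connected and reductive. It contains $\psi(SL_2\times SL_2)$. Since $\psi|_{W_F}$ is bounded, $\lambda(\mathrm{Fr})=s\,q_F^{h/2}$ is a polar decomposition. Hence $V_\lambda=V$, and the centralizer of $\lambda$ is $G_0$.

Lusztig's parametrization [L5, L6] of a unipotent representation $\pi$ with infinitesimal parameter $\lambda$ proceeds in three steps.

1. A unipotent type turns $\pi$ into a simple module over an affine Hecke algebra.
2. Reduction at the compact part of the central character gives a simple module $I$ over $\mathbb H/(r-r_0)$. Here $\mathbb H$ belongs to a cuspidal datum of $G$, $r_0=\frac12\log q_F$, and the central character is $r_0h$.
3. The geometric classification of $\mathbb H$-modules gives $P(\pi)=P_I$.

Steps 1 and 2 preserve unitarity in both directions, by the theorems of Barbasch–Moy [BM] and Barbasch–Ciubotaru [BC, §1.2, case (3), and §2].

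Some normalizations insert the Iwahori–Matsumoto involution. It sends $w$ to $\operatorname{sgn}(w)w$ and $\tilde\xi$ to $-\tilde\xi$, so it also preserves unitarity.

Theorem A now proves Theorem B for $\mathbf G$. The correspondence and the parameter varieties are compatible with products and Weil restriction. So Theorem B holds for all adjoint groups that split over an unramified extension.

**General groups.** Let $\eta:\mathbf G\to\mathbf G_{\rm ad}$ be the adjoint quotient. We use two properties of the unipotent correspondence [S2, S3].

* It is compatible with twisting by unramified characters.
* Suppose $\varphi$ is the image of a parameter $\varphi_{\rm ad}$ of $\mathbf G_{\rm ad}$. Let $\rho$ be an enhancement of $\varphi$ relevant to $\mathbf G$, and let $\rho_{\rm ad}$ be an irreducible constituent of its restriction to the component group of $\varphi_{\rm ad}$. Then $\pi(\varphi,\rho)$ is a direct summand of $\eta^*\pi(\varphi_{\rm ad},\rho_{\rm ad})$.

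The group $\mathbf G^\vee$ is the product of its connected centre and its derived group. So, after a twist by an unramified character, $\psi$ lifts to an Arthur parameter $\psi_{\rm ad}$ of $\mathbf G_{\rm ad}$. The twisting character is unitary because $\psi|_{W_F}$ is bounded. We may therefore assume that the lift exists. The two parameters have the same variety $V$.

Let $\pi\in\Pi_\psi$. Restricting the equivariance decomposes $P(\pi)$ into simple sheaves $P(\pi_{\rm ad})$. By the second property, $\pi$ is a summand of $\eta^*\pi_{\rm ad}$ for each of them.

Characteristic cycles are additive. Hence one of these sheaves has positive multiplicity along the component $C_{\psi_{\rm ad}}$ of $C_\psi$. The corresponding $\pi_{\rm ad}$ lies in $\Pi_{\psi_{\rm ad}}$, so it is unitary. Therefore $\pi$ is unitary. ∎
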